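\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The dispersion method for smooth moduli]{The dispersion method for smooth moduli:\\ all ranges and all residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha_m$ and $\beta_n$ be divisor-bounded sequences of lengths $M,N\geq X^{\varepsilon}$, where $X=MN$, and suppose that one of them is Siegel--Walfisz. We prove that their convolution satisfies the Bombieri--Vinogradov estimate, with the maximum over all reduced residue classes, for the $X^\delta$-smooth moduli up to $X^{1/2+\delta}$, where $\delta=\delta(\varepsilon)>0$. For smooth moduli, the generalized Elliott--Halberstam conjecture therefore holds beyond the square root in every range of $M$ and $N$. The proof rearranges Linnik's dispersion into a family of quadratic forms, which are bounded by the trace method and Weil's estimates. As an application, equidistribution beyond the square root passes from a multiplicative function to its values at primes.
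\end{abstract}

\maketitle

\section{Introduction}

The Bombieri--Vinogradov theorem is at heart a statement about bilinear forms. Given sequences $\boldsymbol\alpha=(\alpha_m)$ and $\boldsymbol\beta=(\beta_n)$ supported on $(M,2M]$ and $(N,2N]$, put $X=MN$ and
$$
E(q,a)=\sum_{mn\equiv a \bmod q}\alpha_m\beta_n-\frac1{\varphi(q)}\sum_{(mn,q)=1}\alpha_m\beta_n .
$$
Suppose that both sequences are bounded by a divisor function $\tau_k$ and that $M,N\geq X^\varepsilon$. Then
\begin{equation}\label{geh}
\sum_{q\leq Q}\ \max_{(a,q)=1}|E(q,a)|\ll_A X(\log X)^{-A}
\end{equation}
for $Q\le X^{1/2}(\log X)^{-B(A)}$, provided that one of the sequences has the following property (see \cite[Theorem 0]{BFI}).

\begin{definition}
A sequence $\boldsymbol\beta$ supported on $(N,2N]$ is \emph{Siegel--Walfisz} if, for some fixed $k$ and every $A>0$, uniformly for $q,\ell\geq1$ and $(a,q)=1$,
$$
\sum_{\substack{n\equiv a\bmod q\\ (n,\ell)=1}}\beta_n-\frac1{\varphi(q)}\sum_{(n,q\ell)=1}\beta_n\ll_A\tau(\ell)^kN(\log 2N)^{-A}.
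$$
\end{definition}

The generalized Elliott--Halberstam conjecture (\cite[Conjecture 1]{BFI}, \cite{Po2}) predicts that \eqref{geh} persists up to $Q=X^{1-\varepsilon}$. The results that pass $X^{1/2}$ by a power of $X$ are of two kinds.

Those of the first kind keep all moduli and fix the class $a$. They require either that one variable be very short, or that the longer variable be slightly larger than both $X^{1/2}$ and $Q$; see \cite{Fo1,Fo2,BFI,FR1} and the recent improvements \cite{DRZ,Pa}. The starting point of this paper is the theorem of Fouvry and Radziwi\l\l\ \cite{FR2}, which treats lengths $X^{1/2\pm\theta}$ with $0<\theta<1/112$. Wright \cite{Wr} has extended this to $\theta<1/68$. As its authors point out, the narrowness of the range limits the use of that theorem.

Those of the second kind ask the moduli to factor. Zhang \cite{Zh} and Polymath \cite{Po1} treat smooth squarefree moduli. Their integer $a$ may be arbitrarily large, but it must be the same for all $q$, and the shorter variable must exceed a fixed power of $X$ larger than $X^{1/5}$. Maynard \cite{Ma} was able to insert the maximum over $a$, for moduli with factors of prescribed sizes and for lengths in a restricted range around $X^{1/2}$. We also mention the recent type II estimates coming from dilation graphs \cite{OA,HLWW}. They allow all lengths, but they are tied to a fixed shift $mn+h$.

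We show that for smooth moduli no restriction is needed on either the lengths or the residue classes. Let $\cQ(X,\delta)$ be the set of $q\leq X^{1/2+\delta}$ with no prime factor exceeding $X^\delta$.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon)>0$ with the following property. Let $k\geq1$, $X=MN$ and $M,N\geq X^\varepsilon$. Let $\boldsymbol\alpha$ and $\boldsymbol\beta$ be complex sequences supported on $(M,2M]$ and $(N,2N]$, with $|\alpha_m|\leq\tau_k(m)$ and $|\beta_n|\leq\tau_k(n)$. If one of them is Siegel--Walfisz, then for every $A>0$
$$
\sum_{q\in\cQ(X,\delta)}\ \max_{(a,q)=1}|E(q,a)|\ll_A X(\log X)^{-A}.
$$
One may take $\delta=\exp(-C/\varepsilon)$ with an absolute constant $C$.
\end{theorem}

The Siegel--Walfisz condition is used only for characters of small conductor. If these are placed in the main term, we save a power of $X$. Put
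$$
E_P(q,a)=\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \cond\chi>P}}\overline\chi(a)\sum_{m,n}\alpha_m\beta_n\chi(mn),
$$
so that $E_1=E$.

\begin{theorem}\label{power}
In the setting of Theorem \ref{main}, without the Siegel--Walfisz condition, we have uniformly for $1\leq P\leq X^{\delta/6}$
$$
\sum_{q\in\cQ(X,\delta)}\ \max_{(a,q)=1}|E_P(q,a)|\ll \frac{X(\log X)^{O_k(1)}}{P}.
$$
\end{theorem}

These theorems fall short of the conjecture in two ways. The gain $\delta$ is very small and depends on $\varepsilon$. More seriously, the moduli must be smooth. Although $\cQ(X,\delta)$ contains a positive proportion of the integers up to $X^{1/2+\delta}$, we prove nothing new about prime moduli.

Here is the idea of the proof. Following Zhang, we write $q=rs$ with $r$ somewhat smaller than $N\le M$, fix $r$, and apply Cauchy's inequality in $m$. Let $a_s$ be the class attached to $rs$. We are led to pairs of congruences
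$$
mn'\equiv a_s \bmod rs,\qquad mn\equiv a_{s'}\bmod rs'.
$$
In Zhang's setting $a_s\bmod r$ does not depend on $s$. Each relevant pair $(n,n')$ then arises from many pairs $(s,s')$, and Cauchy's inequality can be used again to remove $\boldsymbol\beta$. For arbitrary classes a pair $(n,n')$ may arise only once, and this step fails. Instead we attach each of $n,n'$ to the modulus of the \emph{other} congruence, and sort the terms by the common value $z$ of $a_sn$ and $a_{s'}n'$ modulo $r$. The dispersion becomes a sum over $z$ of quadratic forms whose matrices do not involve $\boldsymbol\alpha$ or $\boldsymbol\beta$. We bound their norms by traces of powers, and the average over $z$ supplies the cancellation.

A similar exchange of indices after Cauchy's inequality is used to bound norms of random tensors (see \cite{BM}). The use of traces of local pieces of an arithmetic operator was suggested by \cite{HR} and \cite{OA}. Short exponential sums are treated by the $q$-analogue of van der Corput's method \cite{HB,GR}. The two theorems use neither Deligne's work nor automorphic forms.

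Since every range of type II sums is now available, very little type I information is needed to reach the primes. For an arithmetic function $F$ write
$$
\Delta(F;x,q,a)=\sum_{\substack{n\leq x\\ n\equiv a\bmod q}}F(n)-\frac1{\varphi(q)}\sum_{\substack{n\leq x\\(n,q)=1}}F(n).
$$
We say that $F$ \emph{passes the square root} if there is $\delta>0$ such that for every $A>0$ and $x\geq2$
$$
\sum_{q\in\cQ(x,\delta)}\ \max_{(a,q)=1}|\Delta(F;x,q,a)|\ll_A x(\log x)^{-A}.
$$
For a multiplicative function $g$ define $\Lambda_g$ by $g\log=\Lambda_g*g$. The following corollary is proved in \S\ref{seccor}.

\begin{corollary}\label{cor}
Let $g$ be multiplicative with $|\Lambda_g|\leq k\Lambda$. Suppose that $\Delta(\Lambda_g;x,q,a)\ll_A x(\log x)^{-A}$ for every $A$, uniformly for $(a,q)=1$. If $g$ passes the square root, then so does $\Lambda_g$.
\end{corollary}

With $g=1$ this applies to the primes. It also applies to the normalized Hecke eigenvalues $g=\lambda_f$ of a holomorphic cusp form of level one. In that case $|\Lambda_g|\leq2\Lambda$ by Deligne's bound, the hypothesis on $\Lambda_g$ follows from \cite{Pe}, and the sum of $\lambda_f(n)$ over $n\le x$ in a reduced class modulo $q\leq x^{2/3}$ is $O(x^{1/3+\varepsilon})$ by \cite{Sm}.

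\section{Conventions and lemmas}

\subsection{Conventions}
We put $\cL=\log 2X$ and assume that $X$ is large. The notation $n\sim N$ means $N<n\leq2N$. Implied constants may depend on $k$, $\varepsilon$, $\delta$, $A$ and the constants in the Siegel--Walfisz condition. We write $e(t)=\exp(2\pi it)$, and we interpret $e(a\overline m/q)$ as $0$ when $(m,q)>1$.

We fix a smooth function $w$ with $0\leq w\leq1$, supported on $[1/2,5/2]$ and equal to $1$ on $[1,2]$. Its Fourier transform is $\hat w(\xi)=\int w(t)e(-\xi t)\,dt$. The operator norm of a matrix $\Theta$ is $\|\Theta\|$.

\subsection{Lemmas}
The first lemma is the usual proof of \eqref{geh}, arranged by conductor.

\begin{lemma}\label{sieve}
Let $\boldsymbol\alpha,\boldsymbol\beta$ be as in Theorem \ref{power}, let $0<\delta\leq\varepsilon/2$, and put
$$
\Sigma(P,P')=\sum_{q\leq X}\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ P<\cond\chi\leq P'}}\Big|\sum_{m,n}\alpha_m\beta_n\chi(mn)\Big| .
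$$
Then $\Sigma(P,X^{1/2-\delta})\ll X\cL^{O_k(1)}(P^{-1}+X^{-\delta})$ for $P\ge1$. If one of the sequences is Siegel--Walfisz, then $\Sigma(1,\cL^B)\ll_{A,B}X\cL^{-A}$ for all $A,B$.
\end{lemma}

\begin{proof}
Write $q=f\ell$, where $\chi$ is induced by a primitive character $\chi^*$ modulo $f$. Then $\chi(n)=\chi^*(n)\one_{(n,\ell)=1}$ and $\varphi(q)\geq\varphi(f)\varphi(\ell)$. By Cauchy's inequality and the large sieve \cite[Theorem 7.13]{IK}, the terms with a given $\ell$ and $f\sim F$ contribute
$$
\ll\frac{(F^2+M)^{1/2}(F^2+N)^{1/2}}{\varphi(\ell)F}\,X^{1/2}\cL^{O_k(1)} .
$$
Summing over $\ell$ and dyadic $F$ gives the first bound. If $\boldsymbol\beta$, say, is Siegel--Walfisz and $f>1$, then $\sum_n\beta_n\chi(n)\ll f\tau(\ell)^kN\cL^{-A'}$ for every $A'$. This gives the second bound.
\end{proof}

Let $s\leq X$ be squarefree, $(a,s)=1$ and $Y\geq1$. The part of the congruence $t\equiv a\bmod s$ that comes from large conductors is
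\begin{equation}\label{defpsi}
\psi(t)=\frac1{\varphi(s)}\sum_{\substack{\chi\bmod s\\ \cond\chi>Y}}\overline\chi(a)\chi(t).
\end{equation}
We also put $K(b;m)=\sum_{t\bmod s}\psi(t)e(-bt\overline m/s)$.

\begin{lemma}\label{psi}
The function $\psi$ is real, and
\begin{gather}
\psi(t)\ll X^{o(1)}\sum_{f\mid s}\frac fs\,\one_{t\equiv a\bmod f},\label{psibound}\\
\psi(mn)=\frac1s\sum_{b\bmod s}K(b;m)\,e\Big(\frac{bn}s\Big).\label{inversion}
\end{gather}
Let $d=s/(b,s)$. If $d\leq Y$ then $K(b;m)=0$. In all cases
\begin{equation}\label{Kexp}
K(b;m)=\one_{(m,s)=1}\sum_{f\mid s}\lambda_f\,\frac{\mu(d/(d,f))}{\varphi(d/(d,f))}\,e\Big(-\frac{ab\,\overline{ms/f}}{f}\Big)
\end{equation}
with integers $|\lambda_f|\leq\tau(s)$ independent of $b$ and $m$. In particular $K(b;m)\ll X^{o(1)}$. If $s>Y$, then
\begin{equation}\label{Kapprox}
K(b;m)=e(-ab\overline m/s)+O(X^{o(1)}Y/d).
\end{equation}
\end{lemma}

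\begin{proof}
The orthogonality relation for primitive characters gives
$$
\psi(t)=\one_{(t,s)=1}\sum_{f\mid s}\lambda_f\frac{\varphi(f)}{\varphi(s)}\one_{t\equiv a\bmod f},\qquad \lambda_f=\sum_{\substack{f\mid \ell\mid s\\ \ell>Y}}\mu(\ell/f).
$$
This proves the first assertion and \eqref{psibound}. The Chinese remainder theorem and the evaluation of Ramanujan sums give \eqref{Kexp}. For $f>Y$ we have $\lambda_f=\one_{f=s}$, whence \eqref{Kapprox}. Formula \eqref{inversion} is Fourier inversion. Finally, if $d\leq Y<\cond\chi$, then some prime divides both $\cond\chi$ and $b$. So the Gauss sum $\sum_t\chi(t)e(-bt\overline m/s)$ vanishes.
\end{proof}

For $(r,ss')=1$ and $h\in\mathbb Z$ let
$$
\cB(s,s',h)=\{(b\bmod s,\ b'\bmod s'):\ r(bs'+b's)+h\equiv0\bmod ss'\}.
$$
This set has $(s,s')$ elements if $(s,s')\mid h$, and is empty otherwise.

\begin{lemma}\label{poisson}
Let $\psi,K$ and $\psi',K'$ be as above, with moduli $s$ and $s'$ coprime to $r$. Let $r\leq U\leq X$ and let $\delta>0$ be fixed. For all integers $u,m,m'$ and every $A>0$,
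\begin{multline*}
\sum_{n\equiv u\bmod r}w\Big(\frac nU\Big)\psi(mn)\psi'(m'n)\\
=\frac U{rss'}\sum_{|h|\leq X^\delta rss'/U}\hat w\Big(\frac{hU}{rss'}\Big)e\Big(\frac{hu\,\overline{ss'}}r\Big)\sum_{(b,b')\in\cB(s,s',h)}K(b;m)K'(b';m')+O(X^{-A}).
\end{multline*}
\end{lemma}

\begin{proof}
Insert \eqref{inversion} twice and put $\xi=b/s+b'/s'$. By Poisson summation,
$$
\sum_{n\equiv u\bmod r}w(n/U)e(n\xi)=\frac Ur\sum_{j\in\mathbb Z}e(ju/r)\,\hat w\big(U(j/r-\xi)\big).
$$
Now put $h=jss'-r(bs'+b's)$, and truncate using the rapid decay of $\hat w$.
\end{proof}

We use Weil's bound in two forms. For Kloosterman sums we have \cite[Corollary 11.12]{IK}
\begin{equation}\label{weil}
\Big|\sum_{z\bmod r}e\Big(\frac{cz+c'\overline z}r\Big)\Big|\leq\tau(r)\,r^{1/2}(c,r)^{1/2}.
\end{equation}
Next, let $\mathcal R$ be a nonzero rational function over $\mathbb F_p$ which is a sum of at most $j$ fractions $A/(t-x)$. Then the sum of $e(\mathcal R(t)/p)$ over the $t\in\mathbb F_p$ that are not poles is $O_j(p^{1/2})$; see \cite[\S4]{Po1}.

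Call a $p$-periodic function \emph{polar} if it equals $e(\mathcal R(t)/p)$ for $t\not\equiv x,x' \bmod p$, where $\mathcal R(t)=A/(t-x)+A'/(t-x')$ is a nonzero rational function over $\mathbb F_p$. The last lemma is a form of the Graham--Ringrose method. Gowers norms of much more general functions are bounded in \cite{FKM}.

\begin{lemma}\label{vdc}
Let $B\geq1$ and $c(B)=2^{-\lfloor 3B\rfloor-4}$. Let $2\leq Z\leq T^{1/8}$, and let $Q\leq T^B$ be an integer all of whose prime power divisors are at most $Z$. Let $F=\prod_{p^\nu\|Q}F_p$, where $F_p$ is $p^\nu$-periodic and $|F_p|\leq1$. Suppose that the product of the primes $p\,\|\,Q$ for which $F_p$ is polar is at least $Z$. Then, for every interval $I$ of length at most $T$,
$$
\sum_{t\in I}F(t)\ll_B TZ^{-c(B)} .
$$
\end{lemma}

\begin{proof}
Choose a product $f$ of these primes with $Z\leq f\leq Z^2$. Put $\ell=\lfloor3B\rfloor+2$. Grouping prime powers greedily, write $Q/f=q_1\cdots q_\ell$ with pairwise coprime factors $1\le q_j\leq T^{1/2}$. Accordingly $F=G_0G_1\cdots G_\ell$, where $G_0$ has period $f$ and $G_j$ has period $q_j$.

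Replace $t$ by $t+h_1q_1+\dots+h_\ell q_\ell$ and average over $1\leq h_j\leq f$. This changes the sum by $O_B(T^{3/4})$. For fixed $t$, the factor $G_j$ does not depend on $h_j$. Applying Cauchy's inequality once for each $j$ therefore removes $G_1,\dots,G_\ell$. Since $(q_j,f)=1$, the $2^\ell$-th power of the absolute value of the average is at most $\prod_{p\mid f}\gamma_p$, where
$$
\gamma_p=p^{-\ell-1}\sum_{t\in\mathbb F_p}\ \sum_{\mathbf h\in\mathbb F_p^\ell}\ \prod_{\omega\in\{0,1\}^\ell}\mathcal C^{|\omega|}F_p(t+\omega\cdot\mathbf h)
$$
and $\mathcal C$ is complex conjugation.

Let $x_0\in\{x,x'\}$ be a pole of $\mathcal R$. Outside a proportion $O_\ell(1/p)$ of the $\mathbf h$, we have $x_0+\omega\cdot\mathbf h\notin\{x,x'\}$ for all $\omega\neq0$. Then $\sum_\omega(-1)^{|\omega|}\mathcal R(t+\omega\cdot\mathbf h)$ has a pole at $x_0$, and Weil's bound applies. Hence $\gamma_p\ll_\ell p^{-1/2}$ and $\prod_{p\mid f}\gamma_p\ll_\ell f^{-1/4}$. The lemma follows.
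\end{proof}

\section{Proof of Theorems \ref{main} and \ref{power}}

Theorem \ref{main} follows from Theorem \ref{power} with $P=\cL^B$ and the second part of Lemma \ref{sieve}. We now prove Theorem \ref{power}. By symmetry we assume that $N\leq M$. Fix the absolute constants
$$
c_0=2^{-17},\qquad L=2^{20},\qquad \sigma=\frac1{100L},\qquad\eta=\frac{c_0\sigma}{16}.
$$
We may assume that $\varepsilon\leq\eta$. We take $\delta=\exp(-C/\varepsilon)$ with $C$ large; in particular $\delta\le\varepsilon/1000$.

\subsection{Factorization of the moduli}
We distinguish two cases, and define $R$, $Y$ and $G$ by
$$
\begin{array}{llll}
\text{\emph{balanced case}, }N\geq X^{1/2-\eta}:& R=X^{1/2-\sigma},& Y=X^{\sigma/2},& G=X^{\sigma/8};\\[2pt]
\text{\emph{unbalanced case}, }N< X^{1/2-\eta}:& R=NX^{-\delta},& Y=X^{5\delta},& G=X^{5\delta}.
\end{array}
$$
In both cases $R\geq X^\delta$, $Y\geq P$ and $RY\leq X^{1/2-\delta}$.

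The moduli $q\leq X^{1/2-\delta}$ are covered by Lemma \ref{sieve}. We have trivially $E_P(q,a)\ll PX^{1+o(1)}/q$. Hence the moduli whose squarefull part exceeds $X^\delta$ contribute $\ll PX^{1-\delta/2+o(1)}$, which is acceptable.

Let $q$ be one of the remaining moduli. Start from its squarefull part and multiply by its other prime factors one at a time. This produces a factorization
$$
q=rs,\qquad RX^{-\delta}<r\leq R,\qquad (r,s)=1,\qquad s\text{ squarefree},
$$
and every prime power dividing $q$ is at most $X^\delta$.

Write the characters modulo $q$ as $\chi_r\chi_s$. Those with $\cond\chi_s\leq Y$ have conductor at most $X^{1/2-\delta}$, so their contribution is again covered by Lemma \ref{sieve}. The other characters all occur in $E_P(q,a)$, and they contribute
$$
\sum_{mn\equiv a\bmod r}\alpha_m\beta_n\psi(mn),
$$
with $\psi$ as in \eqref{defpsi}.

Now fix $r$ and a dyadic range $s\sim S$. Let $\cS$ be the set of $s\sim S$ that occur with this $r$. We may assume that $\cS$ is not empty, so that
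\begin{equation}\label{rS}
\tfrac12X^{1/2-\delta}\leq rS\leq X^{1/2+\delta}.
\end{equation}
For each $s\in\cS$ let $a_s$ be any integer coprime to $rs$. Let $\psi_s$ and $K_s$ be the corresponding functions. After summing over $r$ and $S$, Theorem \ref{power} is a consequence of the following bound.

\begin{proposition}\label{prop}
For any complex numbers $c_s$ with $|c_s|\leq1$,
$$
\mathcal D:=\sum_{s\in\cS}c_s\sum_{mn\equiv a_s\bmod r}\alpha_m\beta_n\psi_s(mn)\ll\frac{X^{1-\delta/2+o(1)}}r .
$$
\end{proposition}

Put $J=N/r$. In the balanced case we have
\begin{equation}\label{sizesI}
\tfrac12X^{\sigma-\delta}\leq S\leq X^{\sigma+2\delta},\qquad X^{\sigma-\eta}\leq J\leq X^{\sigma+\delta},\qquad X^\sigma\leq M/r\leq X^{2\sigma}.
\end{equation}
In the unbalanced case we have
\begin{equation}\label{sizesII}
S\geq\tfrac12X^\eta,\qquad X^\delta\leq J\leq X^{2\delta},\qquad\tfrac14X^{-\delta}\leq rS^2/M\leq X^{4\delta}.
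\end{equation}

\subsection{The dispersion}
By Cauchy's inequality in $m$, we have $|\mathcal D|^2\ll MX^{o(1)}W$, where
$$
W=\sum_{s,s'\in\cS}c_s\overline{c_{s'}}\sum_{n,n'}\beta_{n'}\overline{\beta_n}\sum_{\substack{mn'\equiv a_s\bmod r\\ mn\equiv a_{s'}\bmod r}}w\Big(\frac mM\Big)\psi_s(mn')\psi_{s'}(mn).
$$
It is enough to prove that
\begin{equation}\label{goal}
W\ll MJ^2X^{-\delta+o(1)}.
\end{equation}
Write $W=W_0+W_1$, where $W_0$ contains the terms with $(s,s')>G$.

\subsection{Study of $W_0$}
There are $O(S^2/\nu^2)$ pairs with $(s,s')=\nu$. We take absolute values and use \eqref{psibound}.

Suppose first that we are in the balanced case. For given $m$ and $s$, the sum of $|\psi_s(mn')|$ over $n'\sim N$ with $mn'\equiv a_s\bmod r$ is $\ll X^{o(1)}(J/S+1)$. The same holds for the sum over $n$. By \eqref{sizesI},
$$
W_0\ll X^{o(1)}\frac{M(J+S)^2}G\ll MJ^2X^{2\eta+4\delta-\sigma/8+o(1)} .
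$$

In the unbalanced case we sum over $m$ first. Let $f\mid s$, $f'\mid s'$ and $\ell=(f,f')\leq\nu$. The congruences $mn'\equiv a_s\bmod rf$ and $mn\equiv a_{s'}\bmod rf'$ force $a_sn\equiv a_{s'}n'\bmod r\ell$, and they determine $m$ modulo $r[f,f']$. So the number of solutions, multiplied by $ff'/(ss')$, is
$$
\ll N\Big(\frac J\ell+1\Big)\Big(\frac{M\ell}{rS^2}+1\Big)\ll N\Big(\frac{JM}{rS^2}+J+\frac{M\nu}{rS^2}\Big).
$$
Summing over $G<\nu\le2S$, we get
$$
W_0\ll X^{o(1)}MJ^2\Big(\frac1G+\frac{rS^2}{MG}+\frac1J\Big).
$$
In view of \eqref{sizesII}, $W_0$ satisfies \eqref{goal} in both cases.

\subsection{Rearrangement of $W_1$}
The two congruences modulo $r$ in $W$ hold if and only if there is a reduced class $z\bmod r$, necessarily unique, such that
$$
a_sn\equiv z,\qquad a_{s'}n'\equiv z,\qquad m\equiv a_sa_{s'}\overline z\pmod r .
$$
Let
$$
V_z=\{(s,n):\ s\in\cS,\ N/2\leq n\leq5N/2,\ a_sn\equiv z\bmod r\}.
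$$
For $v=(s,n)$ and $v'=(s',n')$ in $V_z$ define
$$
\Theta_z(v,v')=\one_{(s,s')\leq G}\ w\Big(\frac nN\Big)^{1/2}w\Big(\frac{n'}N\Big)^{1/2}\sum_{m\equiv a_sa_{s'}\overline z\bmod r}w\Big(\frac mM\Big)\psi_s(mn')\psi_{s'}(mn).
$$
The matrix $\Theta_z$ is real and symmetric. With $x_{(s,n)}=c_s\overline{\beta_n}$ we have the identity
$$
W_1=\sum_z\ \sum_{v,v'\in V_z}x_v\overline{x_{v'}}\,\Theta_z(v,v').
$$
Here and below $z$ runs over the reduced classes modulo $r$. Since $|V_z|\ll SJ$, it follows that $W_1\ll X^{o(1)}SJ\sum_z\|\Theta_z\|$. Put
$$
D=\frac{X}{r^2S}=\frac{JM}{rS}.
$$
Then \eqref{goal} follows from the bound $\sum_z\|\Theta_z\|\ll rDX^{-\delta}$. By H\"older's inequality, it remains to find an even integer $j$ for which
\begin{equation}\label{trace}
\sum_z\tr\Theta_z^{\,j}\ll rD^jX^{-j\delta}.
\end{equation}
We take $j=L$ in the balanced case and $j=4$ in the unbalanced case. In the next two sections indices are read modulo $j$, and $a_i$, $\psi_i$, $K_i$ stand for $a_{s_i}$, $\psi_{s_i}$, $K_{s_i}$.

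\section{Study of the trace in the balanced case}

\subsection{Poisson summation}
Expand the trace as a sum over cycles $(s_i,n_i)_{1\leq i\leq L}$. Let $m_i$ be the variable of summation in the entry joining the vertices $i$ and $i+1$. Then $\tr\Theta_z^L$ is the sum, over the $\mathbf s\in\cS^L$ with $(s_i,s_{i+1})\leq G$ for all $i$, of
$$
\sum_{\substack{m_1,\dots,m_L\\ m_i\equiv a_ia_{i+1}\overline z\bmod r}}\ \prod_{i=1}^L\Big\{w\Big(\frac{m_i}M\Big)\sum_{n\equiv z\overline{a_i}\bmod r}w\Big(\frac nN\Big)\psi_{i-1}(m_{i-1}n)\psi_{i+1}(m_in)\Big\}.
$$
Apply Lemma \ref{poisson} to each sum over $n$. With $\vartheta=X^\delta/J\leq1$, this introduces frequencies
\begin{equation}\label{freq}
|h_i|\leq\vartheta s_{i-1}s_{i+1},\qquad(b_i,b_i')\in\cB(s_{i-1},s_{i+1},h_i).
\end{equation}
We obtain
\begin{equation}\label{expand}
\sum_z\tr\Theta_z^L\ll1+\Big(\frac J{S^2}\Big)^L\sum_{\mathbf s}\sum_{\mathbf h,\mathbf b,\mathbf b'}\Big|\sum_ze\Big(\frac{cz}r\Big)\prod_{i=1}^L\Phi_i(a_ia_{i+1}\overline z)\Big|,
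\end{equation}
where
$$
c\equiv\sum_{i=1}^Lh_i\,\overline{a_is_{i-1}s_{i+1}}\bmod r,\qquad
\Phi_i(u)=\sum_{m\equiv u\bmod r}w\Big(\frac mM\Big)K_i(b_{i+1};m)K_{i+1}(b_i';m).
$$
For each $i$, the number of choices in \eqref{freq} is at most
\begin{equation}\label{choices}
(s_{i-1},s_{i+1})\big(1+2\vartheta[s_{i-1},s_{i+1}]\big)\leq2S(1+4\vartheta S).
\end{equation}
By \eqref{sizesI} we have $\vartheta S\leq X^{4\eta}$.

\subsection{The terms with $(c,r)\leq r^{1/2}$}
Split the sum $\Phi_i(u)$ into classes modulo $s_is_{i+1}$ and apply Poisson summation. This writes $\Phi_i$ as a linear combination of additive characters modulo $r$. The sum of the absolute values of the coefficients is $\ll X^{o(1)}(S^2+M/r)\ll X^{3\sigma}$.

By \eqref{weil}, the sum over $z$ in \eqref{expand} is then $\ll X^{3\sigma L+o(1)}r^{3/4}$. There are $O(X^{4\sigma L})$ choices of $\mathbf s,\mathbf h,\mathbf b,\mathbf b'$, and $J\leq S^2$. Since $\sigma L=1/100$ and $r\geq X^{2/5}$, these terms contribute
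\begin{equation}\label{generic}
\ll X^{7/100+o(1)}r^{3/4}\ll r .
\end{equation}

\subsection{A pointwise bound for $\Phi_i$}
For the remaining terms we need
\begin{equation}\label{Phi}
\Phi_i(u)\ll\frac Mr\,X^{-c_0\sigma}.
\end{equation}
By Lemma \ref{psi} we may assume that $d=s_i/(b_{i+1},s_i)$ exceeds $Y$. Expand both factors $K$ by \eqref{Kexp}, and let $f\mid s_i$ be the divisor in the first expansion. If $(d,f)\leq Y^{1/2}$, the coefficient is $\ll X^{-\sigma/4+o(1)}$ and we estimate trivially.

Suppose that $(d,f)>Y^{1/2}$. The primes dividing $(d,f)$ but not $s_{i+1}$ have product at least $Y^{1/2}/G=X^{\sigma/8}$. Put $m=u+rt$. Apart from $w$ and a constant, the summand is a product of $p$-periodic functions of $t$, bounded by $1$, over the primes $p\mid s_is_{i+1}$. At each of the primes just described the factor is $e(v\,\overline{(u+rt)}/p)$ with $p\nmid vr$, which is polar.

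Apply Lemma \ref{vdc} with $T=3M/r$, $B=3$ and $Z=X^{\sigma/8}$, and remove $w$ by partial summation. We save $Z^{c(3)}=X^{2c_0\sigma}$, which proves \eqref{Phi}.

\subsection{Counting the remaining frequencies}
The next lemma shows that $c$ rarely has a large common factor with $r$, however the classes $a_s$ are chosen.

\begin{lemma}\label{count}
Let $r_1\mid r$ with $r_1\geq X^{1/5}$. The number of $\mathbf s\in\cS^L$ and $\mathbf h,\mathbf b,\mathbf b'$ satisfying \eqref{freq} and $c\equiv0\bmod r_1$ is $\ll S^{L+2}X^{4\eta L+o(1)}$.
\end{lemma}

\begin{proof}
Put $\theta_i=h_i/(s_{i-1}s_{i+1})$. This is a multiple of $1/[s_{i-1},s_{i+1}]$ with $|\theta_i|\leq\vartheta$, and each value carries $(s_{i-1},s_{i+1})$ pairs $(b_i,b_i')$. Rational numbers with denominator coprime to $r$ can be reduced modulo $r_1$, and the condition on $c$ reads
\begin{equation}\label{relation}
\theta_1\overline{a_1}+\dots+\theta_L\overline{a_L}\equiv0\bmod r_1 .
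\end{equation}
For $3\leq i\leq L$ and $U\geq1$ let $\mathcal P_i(U)$ be the set of classes
$$
\sum_{i<j\leq L}\xi_j\overline{a_j}\bmod r_1,\qquad \xi_j\in\frac1{s_{j-1}s_{j+1}}\mathbb Z,\quad|\xi_j|\leq U .
$$
Let $\mathcal A_i$ be the set of rationals $\theta$ with $|\theta|\leq2$, with denominator at most $4S^2$ and coprime to $r$, and with $\theta\overline{a_i}\in\mathcal P_i(2)$. This set depends only on $s_i,\dots,s_L$ and $s_1$. In particular it does not depend on $s_{i-1}$.

\emph{We claim that the least common denominator $\Pi_i$ of $\mathcal A_i$ is at most $X^{1/10}$.} Suppose not. Choose elements $\theta^{(1)},\dots,\theta^{(t)}$ of $\mathcal A_i$ in turn, each enlarging the common denominator $\Pi$, and stop as soon as $\Pi>X^{1/10}$. Then $t\ll\cL$ and $\Pi\leq4S^2X^{1/10}$. The numbers
$$
u_1\theta^{(1)}+\dots+u_t\theta^{(t)},\qquad u_\nu\in\mathbb Z,\quad 0\leq u_\nu<4S^2,
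$$
represent every class of $\Pi^{-1}\mathbb Z/\mathbb Z$, so they take at least $\Pi$ values. Two of these values differ by $n/\Pi$ with $|n|\leq16tS^2\Pi<r_1$. Hence distinct values remain distinct modulo $r_1$. After multiplication by $\overline{a_i}$ they all lie in $\mathcal P_i(8tS^2)$. But this set has at most
$$
(64tS^4+1)^L\leq X^{5\sigma L}=X^{1/20}
$$
elements, a contradiction. The claim follows.

Fix $\mathbf s$ and choose $\theta_1,\theta_2,\dots$ in order. For $i=1,2$ we use \eqref{choices}. Let $i\geq3$ and let $\theta_1,\dots,\theta_{i-1}$ be given. Any two values of $\theta_i$ that extend to solutions of \eqref{relation} differ by an element of $\mathcal A_i$. Put $\Pi_i'=[\Pi_i,s_{i+1}]$. The denominator of the difference divides
$$
\big([s_{i-1},s_{i+1}],\Pi_i'\big)=\frac{s_{i+1}\,(s_{i-1},\Pi_i')}{(s_{i-1},s_{i+1})}.
$$
So the number of choices of $(\theta_i,b_i,b_i')$ is at most
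$$
(s_{i-1},s_{i+1})+2\vartheta s_{i+1}(s_{i-1},\Pi_i')\leq(1+4\vartheta S)\,(s_{i-1},\Pi_i').
$$
Multiply these bounds, and sum over $s_2,s_3,\dots,s_{L-1}$ in this order. At each step $\Pi_i'$ is independent of the variable $s_{i-1}$ being summed, and
$$
\sum_{s\leq2S}(s,\Pi_i')\leq2S\tau(\Pi_i')\ll SX^{o(1)}.
$$
Finally sum trivially over $s_L$ and $s_1$.
\end{proof}

\subsection{Conclusion}
Apply Lemma \ref{count} to each divisor $r_1>r^{1/2}$ of $r$, and estimate the sum over $z$ in \eqref{expand} by \eqref{Phi}. The terms with $(c,r)>r^{1/2}$ contribute
$$
\ll\Big(\frac J{S^2}\Big)^LS^{L+2}X^{4\eta L+o(1)}\ r\Big(\frac MrX^{-c_0\sigma}\Big)^L=rD^LS^2X^{-6\sigma+o(1)},
$$
because $c_0L=8$ and $4\eta=c_0\sigma/4$. Now $S^2\leq X^{3\sigma}$ and $D\geq X^{\sigma-\delta}$. Together with \eqref{generic} this gives
$$
\sum_z\tr\Theta_z^L\ll rD^LX^{-2\sigma}.
$$
Since $L\delta\leq L\eta=\sigma/2$, we have proved \eqref{trace} in the balanced case.

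\section{Study of the trace in the unbalanced case}

In this section the constants in $O(\delta)$ are absolute. Put
$$
\rho=\varepsilon/20,\qquad T=\lfloor X^\rho\rfloor,\qquad\kappa=\rho\,c(4/\rho)/8,
$$
where $c(\cdot)$ is defined in Lemma \ref{vdc}. We shall prove that
\begin{equation}\label{goalII}
\sum_z\tr\Theta_z^4\ll S^4NX^{O(\delta)-\kappa}.
\end{equation}

\subsection{Poisson summation}
This time we apply Lemma \ref{poisson} to the sum over $m$ in each entry $\Theta_z(v,v')$. By \eqref{sizesII}, the frequencies satisfy $|h|\leq4X^{5\delta}$ and the factor $M/(rss')$ is at most $4X^\delta$. Each set $\cB(s,s',h)$ has at most $G$ elements.

If $h=0$, then $s/(b,s)$ divides $(s,s')$, which is at most $G=Y$. So $K_s(b;n')=0$. If $h\neq0$, then $(b,s)\mid h$, and \eqref{Kapprox} gives
$$
K_s(b;n')=e(-a_sb\overline{n'}/s)+O(X^{O(\delta)-\eta}).
$$
The same holds for $K_{s'}(b';n)$.

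For $\mathbf s\in\cS^4$ consider the lattice
$$
\Gamma(\mathbf s)=\{\mathbf n\in\mathbb Z^4:\ a_1n_1\equiv a_2n_2\equiv a_3n_3\equiv a_4n_4\bmod r\}.
$$
It has $\ll NJ^3\leq NX^{6\delta}$ points in $[0,3N]^4$. Summing over $z$ and over the cycles in $V_z$ amounts to summing over $\mathbf s$ and over $\mathbf n\in\Gamma(\mathbf s)$ with $(n_1,r)=1$, where $z\equiv a_1n_1$.

We fix the worst choice of the four nonzero frequencies $h_i$. Then, for each $\mathbf s$, we fix the worst choice of $(b_i,b_i')\in\cB(s_i,s_{i+1},h_i)$, omitting those $\mathbf s$ for which one of these sets is empty. This gives
\begin{equation}\label{reduceU}
\sum_z\tr\Theta_z^4\ll X^{O(\delta)}\Big(\sum_{\mathbf s}|U(\mathbf s)|+S^4NX^{-\eta}\Big).
\end{equation}
Here, for some integer $c=c(\mathbf s)$,
\begin{gather*}
U(\mathbf s)=\sum_{\mathbf n\in\Gamma(\mathbf s)}F(\mathbf n)\prod_{i=1}^4w\Big(\frac{n_i}N\Big),\\
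F(\mathbf n)=e\Big(\frac{c\,\overline{n_1}}r\Big)\prod_{i=1}^4e\Big(-\frac{a_ib_i\overline{n_{i+1}}}{s_i}\Big)e\Big(-\frac{a_{i+1}b_i'\overline{n_i}}{s_{i+1}}\Big).
\end{gather*}

\subsection{Choice of a direction}
We have no control over the shape of $\Gamma(\mathbf s)$. Nevertheless it always contains a vector $\mathbf d$ with
\begin{equation}\label{direction}
\max_i|d_i|\leq r/T^2,\qquad(d_2,s_1)\leq T^7,\qquad(d_4,s_1)\leq T^7.
\end{equation}
To see this, divide $[0,1)^4$ into $T^8$ cubes of side $T^{-2}$. One of them contains at least $r/T^8$ of the points $(y\overline{a_i}/r\bmod1)_{1\le i\le 4}$, with $y\bmod r$. Subtract one of these points from the others and multiply by $r$. We obtain at least $r/T^8$ vectors of $\Gamma(\mathbf s)$, including $\mathbf 0$, that satisfy the first condition. No two of them agree in any coordinate.

At most $1+2\tau(s_1)r/T^9$ integers $d$ satisfy $|d|\leq r/T^2$ and $(d,s_1)>T^7$. Since $r\geq X^{\varepsilon-2\delta}\geq T^9$, twice this number is less than $r/T^8$. This proves \eqref{direction}.

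Replace $\mathbf n$ by $\mathbf n+t\mathbf d$ in $U(\mathbf s)$, and average over $1\leq t\leq T$. The smooth weight changes by $O(1/T)$, so that
\begin{equation}\label{lines}
U(\mathbf s)\ll\frac{NX^{6\delta}}T+\sum_{\mathbf n\in\Gamma(\mathbf s)\cap[N/2,5N/2]^4}\frac1T\Big|\sum_{t=1}^TF(\mathbf n+t\mathbf d)\Big| .
\end{equation}

\subsection{The exponential sums}
Put
$$
\ell(\mathbf n)=h_1s_4n_4+h_4s_2n_2 .
$$
Call a pair $(\mathbf s,\mathbf n)$ in \eqref{lines} \emph{exceptional} if $(s_1,s_2s_3s_4\ell(\mathbf n))>T$. We first count these pairs.

There are $\ll S^3NJ^2$ choices of $s_2,s_3,s_4,n_2,n_3,n_4$. If $\ell(\mathbf n)\neq0$, the divisor bound leaves $\ll X^{o(1)}S/T$ choices of $s_1$, and then $O(J)$ choices of $n_1$. If $\ell(\mathbf n)=0$, then $s_4$ divides the nonzero integer $h_4s_2n_2$, so there are $\ll S^3NJ^3X^{o(1)}$ such pairs. As $S\geq T$, the number of exceptional pairs is
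\begin{equation}\label{exceptional}
\ll S^4NX^{6\delta+o(1)}/T .
\end{equation}

Now let $(\mathbf s,\mathbf n)$ be a pair that is not exceptional. By the Chinese remainder theorem, $t\mapsto F(\mathbf n+t\mathbf d)$ factors as in Lemma \ref{vdc}, with
$$
Q=r[s_1,s_2,s_3,s_4]\leq X^3\leq T^{4/\rho}.
$$
All prime powers dividing $Q$ are at most $X^\delta\leq T^{1/8}$. Consider the primes $p\mid s_1$ with $p\nmid s_2s_3s_4d_2d_4\ell(\mathbf n)$. By \eqref{direction} and \eqref{sizesII}, their product is at least $S/T^{15}\geq T$.

For such a prime, the definition of $\cB$ gives
$$
b_1\equiv-h_1\overline{rs_2},\qquad b_4'\equiv-h_4\overline{rs_4}\pmod p .
$$
Only the two factors of $F$ with denominator $s_1$ involve $p$. So the factor at $p$ is $e(\mathcal R(t)/p)$, where for some $u\not\equiv0\bmod p$
$$
\mathcal R(t)=\frac{uh_1}{s_2(n_2+td_2)}+\frac{uh_4}{s_4(n_4+td_4)}
=\frac{u\,\ell(\mathbf n+t\mathbf d)}{s_2s_4(n_2+td_2)(n_4+td_4)} .
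$$
This rational function is nonzero, because $p\nmid\ell(\mathbf n)$. Hence the factor is polar. Lemma \ref{vdc} with $Z=T^{1/8}$ and $B=4/\rho$ gives
\begin{equation}\label{saving}
\sum_{t=1}^TF(\mathbf n+t\mathbf d)\ll TX^{-\kappa}.
\end{equation}

\subsection{Conclusion}
The bound \eqref{goalII} follows from \eqref{reduceU}, \eqref{lines}, \eqref{exceptional} and \eqref{saving}. By \eqref{rS} we have $S\leq DX^{2\delta}$, and $N\leq rX^{2\delta}$. Therefore
$$
\sum_z\tr\Theta_z^4\ll rD^4X^{O(\delta)-\kappa}.
$$
The number $\kappa$ does not depend on $\delta$, and $\kappa\geq\exp(-O(1/\varepsilon))$. So \eqref{trace} holds with $j=4$ once $C$ is large enough. This proves Proposition \ref{prop}, and with it Theorems \ref{power} and \ref{main}. \qed

\section{Proof of Corollary \ref{cor}}\label{seccor}

In this section $\cL=\log 2x$. Suppose that $g$ passes the square root with the constant $\delta_1\leq1/10$. Put $\varepsilon=\delta_1/10$, let $\delta_2=\delta(\varepsilon)$ be given by Theorem \ref{main}, and put $\delta=\frac12\min(\delta_1,\delta_2)$. For $t\leq x$ write
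$$
\|F\|_t=\sum_{q\in\cQ(x,\delta)}\ \max_{(a,q)=1}|\Delta(F;t,q,a)| .
$$
If $F(n)\ll x^{o(1)}$ for $n\le x$, then trivially
\begin{equation}\label{trivial}
\|F\|_t\ll(t+x^{1/2+\delta})\,x^{o(1)} .
\end{equation}

Let $g^*$ be the Dirichlet inverse of $g$. The inequality $|\Lambda_g|\leq k\Lambda$ implies that $|g|,|g^*|\leq\tau_k$. Let the superscripts $\leq$ and $>$ denote restriction to $n\leq x^\varepsilon$ and $n>x^\varepsilon$. Vaughan's identity takes the form
$$
\Lambda_g=\Lambda_g^{\leq}+(g^*)^{\leq}*(g\log)-(g^*)^{\leq}*\Lambda_g^{\leq}*g+\big((g^*)^{>}*g\big)*\Lambda_g^{>}.
$$
The first term is negligible by \eqref{trivial}.

For $x^{1-3\varepsilon}\leq t\leq x$ we have $\cQ(x,\delta)\subset\cQ(t,\delta_1)$. Together with \eqref{trivial} this shows that
$$
\|g\|_t\ll_A t\cL^{-A}+x^{1-3\varepsilon+o(1)}\qquad(t\leq x).
$$
By partial summation the same bound holds for $g\log$. The second and third terms have the form $\gamma*F$, where $F$ is $g$ or $g\log$, and $\gamma(d)\ll\tau_{k+1}(d)\cL$ is supported on $d\leq x^{2\varepsilon}$. They are acceptable, because $\|\gamma*F\|_x\leq\sum_d|\gamma(d)|\,\|F\|_{x/d}$.

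In the last term put $\boldsymbol\alpha=(g^*)^>*g$ and $\boldsymbol\beta=\Lambda_g^>/(k\cL)$. Both sequences are supported on integers exceeding $x^\varepsilon$, and are bounded by $\tau_{2k}$ up to $x$. Cut the ranges of $m$ and $n$ into intervals $(M,\lambda M]$ and $(N,\lambda N]$, where $\lambda=1+\cL^{-B}$ and $M,N\geq x^\varepsilon$. There are $O(\cL^{2B+2})$ boxes with $MN<x$. The restriction of $\boldsymbol\beta$ to each interval is Siegel--Walfisz. This follows from the hypothesis on $\Lambda_g$, since the condition $(n,\ell)=1$ removes only $O(\tau(\ell))$ prime powers from such an interval.

On a box with $\lambda^2MN\leq x$ the condition $mn\leq x$ is automatic. If $MN\leq x^{1-\delta_2/2}$ we use \eqref{trivial}. Otherwise $\cQ(x,\delta)\subset\cQ(MN,\delta_2)$, and Theorem \ref{main} saves any power of $\cL$.

On the other boxes we have $x(1-2\cL^{-B})<mn\leq x$. Shiu's theorem \cite{Sh} bounds the sum of $\tau_{2k+1}$ over this interval, in a reduced class modulo $q\le x^{1/2+\delta}$, by $O(x\cL^{O_k(1)-B}/\varphi(q))$. So these boxes contribute $\ll x\cL^{O_k(1)-B}$ in total. Choosing $B$ large in terms of $A$ and $k$ gives $\|\Lambda_g\|_x\ll x\cL^{-A}$. \qed

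\end{document}
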